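\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\EE{{\mathcal E}}
\def\ep{\varepsilon}
\def\End{\operatorname{End}}
\def\Aut{\operatorname{Aut}}
\def\tr{\operatorname{tr}}

\begin{document}
\title[An algebraic cycle of positive height]
{An algebraic cycle of positive height in the\\
Jacobian variety of the Klein quartic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cycle $C-C^-$ of the Klein quartic $C$ has positive height for a pairing defined modulo algebraic equivalence, and we express this height by the Kawazumi--Zhang invariant of $C$. More generally, we bound the height of $X-X^-$ from below whenever the Jacobian of a curve $X$ has a repeated CM factor and the bad fibres of $X$ satisfy one condition. It follows, with no numerical computation, that $X-X^-$ has infinite order modulo algebraic equivalence for every plane quartic with two commuting involutions whose Jacobian is isogenous to $J(C)$, for every CM quartic with octahedral symmetry, and for the modular curves $X(p)$ of all prime levels $p\geq 7$ with $p\equiv 3 \bmod 4$.
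\end{abstract}

\maketitle

\section{Introduction}
Consider a smooth projective curve $X$ of genus $g\geq 2$ over $\Qb\subset\C$. A divisor class $e$ of degree one embeds it in its Jacobian variety $J=J(X)$ by $x\mapsto x-e$. Put $X^-=(-1)_*X$. Modulo algebraic equivalence, the cycle $X-X^-$ does not depend on $e$. It vanishes for hyperelliptic curves, and not for a very general curve of genus at least $3$ (Ceresa \cite{Ce}).

Harris \cite{H} proved its nontriviality for the Fermat quartic. Tadokoro \cite{T1} did so for the Klein quartic $C\colon x^3y+y^3z+z^3x=0$, by evaluating a harmonic volume numerically. Bloch \cite{Bl} and Kimura \cite{Ki}, respectively, showed that these two classes have infinite order; see also \cite{LS}. Further curves were treated by computation in \cite{BST,O,T2}. Shnidman and Sweeting \cite{SS1,SS2} recently proved infinite order for many curves in families, among them quartics with an action of $S_4$. Their invariants come from loops in the dual graphs of bad fibres, so they vanish if $J$ has complex multiplication (CM). Gao and Zhang \cite{GZ} proved that the height of the cycle is positive at the points of large height in a dense open subset of the moduli space. This does not decide the sign for a given curve such as $C$.

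To a simple CM factor $B$ of $J$ and a complex embedding of its CM field, we attach in Section \ref{cycle} a height pairing $[\ ,\ ]$ on homologically trivial $1$-cycles modulo algebraic equivalence. We put
$$t(X)=\tfrac14[X-X^-,X-X^-].$$
For plane quartics we obtain the following.

\begin{thm}\label{main1}
Let $X$ be a smooth plane quartic whose Jacobian is isogenous to $E^3$, where $E$ is an elliptic curve with CM by a field $K$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\Aut(X)$ contains $(\Z/2)^2$, and $2$ splits in $K$.
\item[(b)] $\Aut(X)$ contains $S_4$.
\end{enumerate}
Then $t(X)\geq 3/4$. In particular, no nonzero multiple of $X-X^-$ is algebraically equivalent to zero. For the Klein quartic,
$$t(C)=\langle\Delta_e,\Delta_e\rangle=\tfrac34\,\omega_a^2=\tfrac34\,\varphi(C)\geq\tfrac34 .$$
\end{thm}

Here $\langle\Delta_e,\Delta_e\rangle$ is the Beilinson--Bloch height of the modified diagonal in $C^3$, with $4e$ canonical, $\omega_a$ is the admissible dualizing sheaf, and $\varphi$ is the Kawazumi--Zhang invariant \cite{Z2}. Since $2$ splits in $\Q(\sqrt{-7})$, case (a) covers every quartic with two commuting involutions whose Jacobian is isogenous to $J(C)$. These curves are dense in a three-dimensional family. Case (b) contains both the Fermat and the Klein quartic. We know of no earlier proof that the height is nonzero for $C$.

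Theorem \ref{main1} comes from a result valid in every genus. Condition $(*)$ below is stated in Definition \ref{star}. It is automatic at the places of potentially good reduction of $X$.

\begin{thm}\label{main2}
Suppose that a simple CM abelian variety $B$ occurs in $J(X)$ with multiplicity $n\geq2$, and that $(*)$ holds. Then
$$t(X)\geq\frac{n(n-1)^2}{2(n+1)(g-1)},$$
and $X-X^-$ has infinite order modulo algebraic equivalence.
\end{thm}

The Klein quartic is the modular curve $X(7)$. We verify $(*)$ for $X(p)$ for every prime $p\geq7$ with $p\equiv3\bmod 4$ (Corollary \ref{modular}). For results on modular curves modulo rational equivalence, see \cite{KLQY}.

Following Zhang \cite{Z2}, we compute heights as triple intersection numbers on $X\times X$ and restrict to the diagonal; see also de Jong \cite{dJ}. The new point is the use of the CM. It gives a Poincar\'e bundle which is trivial on the diagonal. A suitable combination of this bundle with the usual one is insensitive to algebraically trivial cycles, and its local terms are positive, whereas in Zhang's formula they are negative. For $C$ the outcome is
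$$t(C)=\tfrac23M^2+\EE,$$
where $M^2\geq0$ is a N\'eron--Tate height of the curve and $\EE>0$ is a Dirichlet energy.

\section{Heights on the Jacobian variety}\label{heights}
All objects are defined over a number field $F$, which we enlarge when necessary. Put $w_v=[F_v:\Q_v]/[F:\Q]$, and let $|\ |_v$ extend the usual absolute value of $\Q_v$. We allow real linear combinations of line bundles. Adelic metrics are integrable in the sense of \cite{Z1}, and arithmetic intersection numbers are divided by $[F:\Q]$. We use four standard facts.

\smallskip\noindent
(A) For adelic line bundles on a projective variety of dimension $d$ and a nonzero rational section $s$ of $L_0$, we have \cite{CT}
$$L_0\cdots L_d=L_1\cdots L_d\cdot\operatorname{div}s-\sum_vw_v\int\log\|s\|_v\,c_1(L_1)_v\cdots c_1(L_d)_v .$$
At finite places the integrals are over Berkovich spaces. For semipositive metrics the measure is positive, and its mass is the geometric intersection number.

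\smallskip\noindent
(B) For a flat projective morphism $\pi$ of relative dimension $d$, the Deligne pairing $\langle L_0,\dots,L_d\rangle$ is an adelic line bundle on the base, of class $\pi_*(L_0\cdots L_d)$. It commutes with base change and satisfies the projection formula \cite[Chapter 4]{YZ}. In particular, the height of the fibres is a Weil height for this class.

\smallskip\noindent
(C) A symmetric (resp.\ antisymmetric) line bundle on an abelian variety has a canonical adelic metric, characterized by $[2]^*L=4L$ (resp.\ $2L$) \cite{Z1}. We always use these metrics. They are compatible with homomorphisms. Ample symmetric bundles are semipositive, and their intersection numbers on subvarieties are nonnegative. Antisymmetric bundles are flat on curves, that is, $c_1(L)_v=0$ for all $v$.

\smallskip
For the last fact we need the energy of a real measure $\nu$ of total mass zero on $X$ at a place $v$. It is
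$$I_v(\nu)=\int u\,\nu,\qquad\text{where } -dd^cu=\nu .$$
If $v$ is infinite, then $\nu$ is a smooth form, $dd^c=\frac{i}{\pi}\partial\bar\partial$, and $I_v(\nu)=\frac1{2\pi}\int|\nabla u|^2$. For finite $v$, fix a regular semistable model $\mathcal X$ of $X$ with geometrically irreducible fibre components $Y_a$, and let $\xi_a$ be the corresponding Berkovich points. Then $\nu$ is supported on the $\xi_a$, and $u$ is a function on these points. With $\pi_v$ a uniformizer,
$$dd^cu=(-\log|\pi_v|_v)^{-1}\sum_{a,b}(Y_a\cdot Y_b)\,u(\xi_b)\,\delta_{\xi_a}.$$
In both cases $I_v(\nu)\geq0$.

Let $\theta$ be the symmetric theta class on $J$. Put $P=m^*\theta-\theta'-\theta''$ on $J\times J$, where $m$ is the addition and $L',L''$ denote the pullbacks of $L$ from the two factors of a product. The height for $P$ is an inner product $(\ ,\ )$ on $J(\Qb)\otimes\R$, with norm $\|\ \|$. The adjoint of $S\in\End(J)\otimes\R$ is its Rosati transform $S^\dagger$.

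\smallskip\noindent
(D) Let $L$ be a hermitian line bundle on $\mathcal X$ of degree zero on $X$. Its generic fibre also has a flat extension to $\mathcal X$. Comparing the two and applying the Faltings--Hriljac theorem \cite{F}, one has
$$L^2=-\|L\|^2-\sum_vw_vI_v(c_1(L)_v).$$

Define $P_S=(S\times1)^*P$ for endomorphisms $S$, and extend this $\R$-linearly. Let $2\theta_S$ be the restriction of $P_S$ to the diagonal. Then $\theta_1=\theta$, and $\theta_S=0$ if $S^\dagger=-S$. Write $j(x)=x-e$ and $M_S=j^*\theta_S$. We keep the name $P_S$ for the pullback by $j\times j$. On $X\times X$ the line bundle underlying $P$ is $e'+e''-\Delta$, where $\Delta$ is the diagonal. For a line bundle $L$ on $X$, put $s(L)=L-(\deg L)e\in J(\Qb)\otimes\R$.

\begin{lem}\label{deligne}
For adelic line bundles $L,N$ on $X$, we have on $X\times X$
$$L'\cdot N''\cdot P_S=(S\,s(L),s(N)),$$
$$P_S^2\cdot L'=-2M_{S^\dagger S}\cdot L,\qquad P_S^2\cdot L''=-2M_{SS^\dagger}\cdot L .$$
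\end{lem}
\begin{proof}
Let $\mathcal P=(1\times j)^*P$ on $J\times X$, and take Deligne pairings along $X$. The bundle $\langle\mathcal P,N\rangle$ on $J$ is $P|_{J\times\{s(N)\}}$. The pairing of the two pullbacks of $\mathcal P$ to $J\times J\times X$ is $-P$ \cite{MB}. By multilinearity and base change, $[2]^*$ multiplies these adelic bundles by $2$ and by $4$. Hence their metrics are canonical.

Let $S,S_1$ be endomorphisms. Pull the first bundle back by $S\circ j$. The result is flat, so (A) and the projection formula give the first equality. Pulling the second back by $(Sj,S_1j)$ gives $P_S\cdot P_{S_1}\cdot L'=-2M_{S_1^\dagger S}\cdot L$. Both identities extend linearly to real coefficients. Exchanging the factors replaces $S$ by $S^\dagger$.
\end{proof}

\section{The algebraic cycle $X-X^-$ and a height pairing}\label{cycle}
Let $B$ be a simple CM abelian variety of multiplicity $n\geq2$ in $J$, and let $J\to A$ be a quotient isogenous to $B^n$. The CM field $K$ of $B$ is a factor of the centre of $\End(J)\otimes\Q$. Fix $\sigma\colon K\to\C$ and write
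$$H^1(J,\C)=V\oplus\overline V\oplus W.$$
Here $V$ is the $\sigma$-eigenspace, and $W$ is the sum of the eigenspaces of the centre other than $V$ and $\overline V$. The space $V$ has dimension $n$ and is purely of type $(1,0)$ or $(0,1)$.

Let $\ep\in K\otimes\R$ be the projector onto $V\oplus\overline V$. Let $\iota\in K\otimes\R$ act on the three summands by $i,-i,0$. Then $\ep^\dagger=\ep$ and $\iota^\dagger=-\iota$. We identify $\ep(\End(J)\otimes\R)$ with the algebra of complex $n\times n$ matrices, so that $\dagger$ is the conjugate transpose. Choose a basis
$$H_0=\ep/\sqrt n,\quad H_1,\dots,H_{n^2-1}$$
of the hermitian matrices, orthonormal for the trace form. Put $\theta_{(k)}=\theta_{H_k}$. We define two polynomials in adelic line bundles on $J\times J$:
$$R=\tfrac14(P_\ep^2-3P_\iota^2),\qquad
Q=R\cdot P-\sum_{k\geq0}\theta_{(k)}'\,\theta_{(k)}''\,P_{1-\ep}.$$

\begin{defn}
For $1$-cycles $Z_1,Z_2$ on $J$, put $[Z_1,Z_2]=-Q\cdot(Z_1\times Z_2)\in\R$.
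\end{defn}

This pairing is symmetric, and it changes sign when $(-1)_*$ is applied to one argument. Therefore $t(X)=-Q\cdot(X\times X)$.

We first determine the cohomology class of $Q$. Let $T\subset H^3(J,\C)$ be the sum of $(\wedge^2V)\wedge(V\oplus W)$ and its complex conjugate.

\begin{lem}\label{forms}
There is an invariant form $\eta\in V\otimes\overline V$ on $J\times J$ such that the curvature form of $R$ is
$$\eta^2+\bar\eta^2+\sum_{k\geq0}c_1(\theta_{(k)}')\,c_1(\theta_{(k)}'').$$
The same holds at every infinite place. The class of $Q$ lies in $T\otimes T$.
\end{lem}
\begin{proof}
Since $R$ is even in $\iota$, we may assume that $V$ has type $(1,0)$. Choose a basis $dz_1,\dots,dz_n$ of $V$, orthonormal for $\frac i2\int_X\alpha\wedge\bar\beta$. Write $dw_r$ for the same forms on the second factor, and put $\eta=\frac i2\sum_rdz_r\wedge d\bar w_r$. Then $c_1(P_\ep)=\eta+\bar\eta$ and $c_1(P_\iota)=i\eta-i\bar\eta$. So $R$ has curvature $\eta^2-\eta\bar\eta+\bar\eta^2$.

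The forms $c_1(\theta_{(k)})$ are $\frac i2\sum h_{rs}dz_r\wedge d\bar z_s$, where $(h_{rs})$ runs over an orthonormal basis of the hermitian matrices. Hence
$$\sum_kc_1(\theta_{(k)}')c_1(\theta_{(k)}'')
=\Bigl(\frac i2\Bigr)^2\sum_{r,s}dz_r\wedge d\bar z_s\wedge dw_s\wedge d\bar w_r=-\eta\bar\eta .$$
Writing $P=P_\ep+P_{1-\ep}$, we find that $Q$ has class
$\eta^3+\bar\eta^3+(\eta^2+\bar\eta^2)c_1(P_{1-\ep})$. Finally, $c_1(P_{1-\ep})\in W\otimes W$.
\end{proof}

\begin{lem}\label{hodge}
Let $Y$ be a smooth projective curve. Every morphism of Hodge structures $\gamma\colon H^3(J,\Q)\to H^1(Y,\Q)(-1)$ vanishes on $T$.
\end{lem}
\begin{proof}
Let $G$ be the complexified Mumford--Tate group of $J\times J(Y)$. It is generated by the $\Aut(\C)$-conjugates $\mu$ of the Hodge cocharacter, and it acts on $V$ by a character $\chi$. Suppose that $\gamma$ is nonzero on $(\wedge^2V)\wedge U$ for an irreducible submodule $U\subset V\oplus W$. Then $\chi^2\otimes U$ embeds in $H^1(Y,\C)(-1)$, where each $\mu$ has weights $1$ and $2$. The weights on $H^1(J,\C)$ are $0$ and $1$. It follows that each $\mu$ acts on $U$ with the single weight $1-\langle\chi,\mu\rangle$.

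The same is true of $\overline V$, which is dual to $V$ under the polarization. Thus $G$ acts on $U$ and $\overline V$ by the same character. The commutant of $G$ on $H^1(J,\C)$ is given by $\End(J)\otimes\C$, so the isotypic components are the eigenspaces of the centre. Hence $U\subset\overline V$, a contradiction. Complex conjugation handles the other half of $T$.
\end{proof}

\begin{lem}\label{flat}
Let $\Gamma\to J$ and $Z\to J$ be morphisms from a projective surface and a projective curve. At every place, the measure defined by $Q$ on $\Gamma\times Z$ is zero.
\end{lem}
\begin{proof}
Suppose that the bundles $L_r\pm N_r$ are semipositive for $r=1,2,3$. Write $2N_r=(L_r+N_r)-(L_r-N_r)$ and expand. This shows that the total variation of $c_1(N_1)c_1(N_2)c_1(N_3)$ is at most the geometric degree of $L_1L_2L_3$.

Apply this to each monomial of $Q$. All the endomorphisms involved have operator norm at most $1$. For a factor $P_S$ we may therefore take $L=2(\lambda\theta'+\lambda^{-1}\theta'')$, with any $\lambda>0$. For $\theta_{(k)}'$ and $\theta_{(k)}''$ we take $2\theta'$ and $2\theta''$. The only cubic monomial in $\theta',\theta''$ which can have nonzero degree on $\Gamma\times Z$ is $(\theta')^2\theta''$. So the bound is a constant times $\lambda$. Let $\lambda\to0$.
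\end{proof}

\begin{prop}\label{algebraic}
If $Z_1$ is algebraically equivalent to zero and $Z_2$ is homologous to zero, then $[Z_1,Z_2]=0$. Consequently $t(X)$ is independent of $e$, and $t(X)\neq0$ implies that $X-X^-$ has infinite order modulo algebraic equivalence.
\end{prop}
\begin{proof}
For cycles over $\Qb$, algebraic equivalence over $\C$ and over $\Qb$ agree, by specialization. We may thus assume $Z_1=\Gamma_*D$. Here $D$ is a divisor of degree zero on a smooth projective curve $Y$ over $\Qb$, and $\Gamma\subset Y\times J$ is a surface flat over $Y$. Put $f(y)=Q\cdot(\Gamma_y\times Z_2)$ for $y\in Y(\Qb)$, and extend $f$ additively to divisors.

Apply (A) on $\Gamma\times Z_2$, with $L_0$ trivial and $s$ a rational function on $Y$. Lemma \ref{flat} gives $f(\operatorname{div}s)=0$. Hence $f$ induces a homomorphism $J(Y)(\Qb)\to\R$.

By (B), $f$ is a Weil height for the class $\Gamma^*Q_*Z_2\in\operatorname{Pic}^0(Y)\otimes\R$, where $Q$ is viewed as a correspondence. Write $Q=\sum r_\alpha Q_\alpha$ with rational correspondences $Q_\alpha$ and real numbers $r_\alpha$ linearly independent over $\Q$. By Lemmas \ref{forms} and \ref{hodge}, the map $\Gamma^*Q_*\colon H_3(J,\R)\to H^1(Y,\R)$ is zero. So each $\Gamma^*Q_{\alpha*}$ is zero on $H_3(J,\Q)$. Functoriality of the Abel--Jacobi map gives $\Gamma^*Q_{\alpha*}Z_2=0$ in $\operatorname{Pic}^0(Y)\otimes\Q$.

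Therefore $f$ is bounded on $Y(\Qb)$. Every point of $J(Y)$ is a sum of $g(Y)$ differences of points of $Y$. The homomorphism induced by $f$ is then bounded, and so it is zero.
\end{proof}

\section{The value of the height pairing at $X-X^-$}
Put $M=M_\ep$, $M_k=M_{H_k}$ and $s_k=s(M_k)$. Then $\deg M=n$, $M_0=M/\sqrt n$, and $\deg M_k=0$ for $k\geq1$.

We may assume that $A$ has good reduction everywhere. The map $X\to A$ then extends to $\mathcal X$. The bundles $P_\ep$, $P_\iota$ and $\theta_{(k)}$ are pulled back from $A\times A$ and $A$. Hence their metrics on $X\times X$ and $X$ are induced by line bundles on $\mathcal X\times\mathcal X$ and $\mathcal X$. We define
$$\nu_{k,v}=c_1(M_k)_v,\qquad \EE_v=\sum_{k\geq1}I_v(\nu_{k,v})\geq0,\qquad\EE=\sum_vw_v\EE_v .$$
These quantities do not depend on $e$, and $\EE_v=0$ at the places of good reduction of $X$.

\subsection{A condition at the bad places}
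Let $v$ be a finite place and $A_v$ the geometric special fibre of $A$. Choose a prime $\ell$ different from the residue characteristic and an isomorphism $\Qb_\ell\cong\C$. By specialization, $V$ and $\overline V$ become subspaces of $H^1(A_v,\Qb_\ell)$. Each component $Y$ of the fibre of $\mathcal X$ maps to $A_v$, and so defines a linear form $\int_Y$ on $H^2(A_v,\Qb_\ell)$.

\begin{defn}\label{star}
A component $Y$ satisfies $(*)$ if $\int_Y$ vanishes on $\wedge^2V$ and on $\wedge^2\overline V$. We say that $(*)$ holds for $X$ if it holds for all components at all finite places.
\end{defn}

Rational components are contracted in $A_v$. So only the components of positive genus matter, and the condition can be tested on any semistable model.

\begin{lem}\label{criteria}
A component $Y$ satisfies $(*)$ in each of the following cases.
\begin{enumerate}
\item $X$ has good reduction at $v$.
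\item $B$ is an elliptic curve with ordinary reduction at $v$.
\item $Y$ is stable under a group $G\subset\Aut(X)$ with $(\wedge^2V)^G=0$.
\item $Y$ is fixed pointwise by a group $G\subset\Aut(X)$ with $V^G=0$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (1), $\int_Y=\int_X$, which kills forms of type $(2,0)$ and $(0,2)$.

In case (2), let $\psi$ be the alternating form on $H^1$ given by a polarization of $A$. The spaces $V$ and $\overline V$ are isotropic for $\psi$. Let $f$ be the homomorphism to $A_v$ from the Jacobian of the normalization of $Y$. Composing $ff^\vee$ with the polarization gives $u\in\End(A_v)\otimes\Q$ such that $\int_Y\alpha\wedge\beta=\pm\psi(\alpha,u^*\beta)$. Since $B$ has ordinary reduction, $K$ is central in $\End(A_v)\otimes\Q$. So $u^*$ preserves $V$ and $\overline V$.

For the last two cases, note that $\Aut(X)$ preserves $V$ and $\overline V$. In case (3), the form $\int_Y$ is $G$-invariant. In case (4), the pullback maps from $V$ and $\overline V$ to $H^1(Y)$ are $G$-invariant. In either case the maps in question vanish.
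\end{proof}

\subsection{A formula for the height}

\begin{prop}\label{formula}
If $(*)$ holds, then for every $e$
$$t(X)=\frac{n-1}{n}M^2+\EE-\|\ep s_0\|^2+\sum_{k\geq1}\|(1-\ep)s_k\|^2 .$$
\end{prop}
\begin{proof}
Let $N$ be a flat extension of the class $M-ne$. Then $\bar e=(M-N)/n$ is a hermitian extension of $e$ to $\mathcal X$, with curvature $\mu_v=c_1(M)_v/n$. Put
$$\bar\Delta=\bar e'+\bar e''-P .$$
This is $\mathcal O(\Delta)$ with an adelic metric. Let $g_v=-\log\|1\|_v$ be its Green function.

\smallskip
\emph{Local terms.} For finite $v$, let $\xi_{ab}$ be the Berkovich point of $X\times X$ attached to $Y_a\times Y_b$. For a measure $\nu$ on the points $\xi_a$, write $\nu\otimes\nu=\sum\nu(\xi_a)\nu(\xi_b)\delta_{\xi_{ab}}$. For infinite $v$, let $\nu\otimes\nu$ be the product measure. We claim that the measure of $R$ on $X\times X$ is
\begin{equation}\label{measure}
n\,\mu_v\otimes\mu_v+\sum_{k\geq1}\nu_{k,v}\otimes\nu_{k,v}.
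\end{equation}
At infinite places this follows from Lemma \ref{forms}, because $\eta^2$ vanishes on $X\times X$ and $\nu_{0,v}=\sqrt n\,\mu_v$. At a finite place the measure is supported on the points $\xi_{ab}$, and its mass at $\xi_{ab}$ is the degree of $R$ on $Y_a\times Y_b$. We compute this degree in cohomology by the same lemma. The classes $\eta^2$ and $\bar\eta^2$ contribute zero by $(*)$. This proves \eqref{measure}.

Next we claim that, for $\nu$ of total mass zero,
\begin{equation}\label{green}
\int g_v\;\nu\otimes\nu=I_v(\nu).
\end{equation}
Since $P$ is flat on $\{x\}\times X$, the restriction of $\bar\Delta$ to this curve is $\mathcal O(x)$ with curvature $\mu_v$. For infinite $v$ we get $-dd^cg_v(x,\cdot)=\delta_x-\mu_v$. Integrating against $\nu$ in $x$ gives \eqref{green}.

For finite $v$, take a point $x$ over an unramified extension of $F_v$ which reduces to $Y_a$. The model metric on $\mathcal O(x)$ has curvature $\delta_{\xi_a}$, and gives the section $1$ norm $1$ at every $\xi_b$. Comparing the two metrics, we see that $u(\xi_b)=g_v(x,\xi_b)$ satisfies $-dd^cu=\delta_{\xi_a}-\mu_v$. Let $x$ run through points with distinct reductions on $Y_a$. Then $(x,\xi_b)$ tends to $\xi_{ab}$. By continuity, the function $\xi_b\mapsto g_v(\xi_{ab})$ satisfies the same equation, and \eqref{green} follows as before.

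\smallskip
\emph{Global terms.} Since $s(e)=0$, Lemma \ref{deligne} gives $\bar e'\cdot\bar e''\cdot P=0$. Hence $\bar e'\cdot\bar e''\cdot\bar\Delta=2\bar e^2$. Computing the same number by (A), we obtain
\begin{equation}\label{constant}
\sum_vw_v\int g_v\;\mu_v\otimes\mu_v=\bar e^2 .
\end{equation}
On the diagonal, $P_\ep$ restricts to $2M$ and $P_\iota$ restricts to $0$. So (A) and \eqref{measure}--\eqref{constant} give
$$R\cdot\bar\Delta=M^2+n\bar e^2+\EE .$$
Since $\iota^\dagger\iota=\iota\iota^\dagger=\ep$, Lemma \ref{deligne} gives $R\cdot\bar e'=R\cdot\bar e''=M\cdot\bar e$. Therefore
$$-R\cdot P=M^2-2M\cdot\bar e+n\bar e^2+\EE=\frac{n-1}nM^2+\frac1nN^2+\EE .$$
The class of $N$ is $\sqrt n\,s_0$, so $N^2=-n\|s_0\|^2$ by (D). The remaining terms of $-Q$ contribute $\sum_{k\geq0}\|(1-\ep)s_k\|^2$, again by Lemma \ref{deligne}. Adding them proves the formula.
\end{proof}

\subsection{Lower bounds}

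\begin{lem}\label{average}
For every $e$,
$$M^2\geq\frac n{n+1}\Bigl(\EE+\sum_{k\geq1}\|s_k\|^2\Bigr).$$
Equality holds if $B$ is an elliptic curve.
\end{lem}
\begin{proof}
Let $H$ be a hermitian projector of rank one. The class $\theta_H$ is a limit of ample classes, so $M_H^2\geq0$ by (C). The mean of $H\otimes H$ over all such projectors is
$$\frac1{n(n+1)}\Bigl(\ep\otimes\ep+\sum_{k\geq0}H_k\otimes H_k\Bigr).$$
Hence $(1+\frac1n)M^2+\sum_{k\geq1}M_k^2\geq0$. Now apply (D) to each $M_k$.

Suppose that $B$ is an elliptic curve. The projectors $H$ in $\End(J)\otimes\Q$ are then dense. For such $H$, the class $\theta_H$ is pulled back from a symmetric class $L$ on an elliptic quotient of $J$. The relation $[2]^*L=4L$ gives $16L^2=4L^2$, so $L^2=0$. Thus $M_H^2=0$ for these $H$, and by continuity for all $H$.
\end{proof}

In the next lemma we use the entries of a projector as test functions, as in the eigenvalue estimate of Bourguignon, Li and Yau \cite{BLY}.

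\begin{lem}\label{test}
At every infinite place, $\EE_v\geq\dfrac{(n-1)^2}{4(g-1)}$.
\end{lem}
\begin{proof}
The forms $dz_1,\dots,dz_n$ of Lemma \ref{forms} define a map $X\to\PP^{n-1}$ under which $\mathcal O(1)$ has degree $d\leq2g-2$. Embed $\PP^{n-1}$ in the hermitian matrices as the set of projectors of rank one, and let $\Pi$ be the composite map. The functions $u_k=\nu_{k,v}/c_1(M)_v$ are the coordinates of $\Pi$ in an orthonormal basis, and $u_0=1/\sqrt n$. Since $\tr\Pi^2=1$,
$$\sum_{k\geq1}\int u_k\,\nu_{k,v}=\Bigl(1-\frac1n\Bigr)\deg M=n-1 .$$
The metric induced on $\PP^{n-1}$ is a Fubini--Study metric. A line is a sphere of radius $1/\sqrt2$, with area $2\pi$. The Dirichlet integral of a holomorphic map is twice its area, so
$$\sum_{k\geq1}\frac1{2\pi}\int|\nabla u_k|^2=2d .$$
The Cauchy--Schwarz inequality for the Dirichlet form gives $(n-1)^2\leq2d\,\EE_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
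By Proposition \ref{formula} and Lemma \ref{average}, for every $e$ we have
$$t(X)\geq\frac{2n}{n+1}\EE-\|s_0\|^2 .$$
Replacing $e$ by $e+x$ adds $\ep x$ to the class of $M$, and hence adds $(\ep-n)x$ to $\sqrt n\,s_0$. The operator $\ep-n$ is invertible because $n\geq2$. Moreover, $J(\Qb)$ is divisible and $J(F)\otimes\Q$ is dense in $J(F)\otimes\R$. So we can make $\|s_0\|$ arbitrarily small.

Neither $t(X)$ nor $\EE$ depends on $e$. Thus $t(X)\geq\frac{2n}{n+1}\EE$. The weights of the infinite places add up to $1$, so Lemma \ref{test} gives the stated bound. Proposition \ref{algebraic} gives the last assertion.
\end{proof}

\subsection{The Klein quartic and the quartics isogenous to it}
Let $X$ be a smooth plane quartic with $G\cong(\Z/2)^2$ in $\Aut(X)$. Each of the three involutions $\tau_r\in G$ has four fixed points. By the Riemann--Hurwitz formula, $X/G=\PP^1$. The fixed points of $\tau_r$ lie over the two roots of a binary quadratic form $q_r$. The quotient $E_1=X/\tau_1$ is the elliptic curve $y^2=q_2q_3$, and similarly for $E_2$ and $E_3$. The Jacobian is isogenous to $E_1\times E_2\times E_3$, and $G$ acts on the factors by its three nontrivial characters.

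\begin{lem}\label{tree}
If $J$ has potentially good reduction at a place $v$ of odd residue characteristic, then so does $X$.
\end{lem}
\begin{proof}
In the Berkovich line at $v$, let $I_r$ be the segment joining the roots of $q_r$. Since $E_1$ has potentially good reduction, its four branch points have distinct reductions in a suitable coordinate. So $I_2$ and $I_3$ meet in exactly one point, and they leave it in four distinct directions. The same holds for the other two pairs.

Three segments in a tree which meet pairwise have a common point. At this point all six directions are distinct. Thus $q_1q_2q_3$ has separable reduction in a suitable coordinate, and the tame cover $X\to\PP^1$ has potentially good reduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $B=E$, so that $n=g=3$ and $\ep=1$. The bound of Theorem \ref{main2} is $3/4$, and we have to verify $(*)$.

In case (a), Lemma \ref{tree} and Lemma \ref{criteria}(1) apply at the odd places. Above $2$ the curve $E$ has ordinary reduction by Deuring's criterion, so Lemma \ref{criteria}(2) applies.

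In case (b), let $G$ be the normal subgroup of order $4$ in $S_4$. A fibre of the stable model has at most three components of positive genus. Every homomorphism $S_4\to S_3$ kills $G$, so each of these components is $G$-stable. The representation $\wedge^2V$ is the sum of the three nontrivial characters of $G$. Hence Lemma \ref{criteria}(3) applies.

Now let $X=C$. We recall from \cite{El} that $\Aut(C)=\mathrm{PSL}_2(\mathbb F_7)\supset S_4$ and that $J(C)$ is isogenous to $E^3$ with $K=\Q(\sqrt{-7})$. Moreover, $V\otimes\overline V$ is the sum of the trivial representation and an irreducible one of dimension $8$. The equation of $C$ is smooth modulo $2$. By Lemma \ref{tree}, $C$ therefore has potentially good reduction everywhere. All infinite places give the same Riemann surface, so $\EE=\EE_v$ for any infinite $v$.

Choose $e$ with $4e=K_C$. The class of $M$ is $e+\frac12K_C=3e$, so $s_0=0$. The class $e$ is invariant up to torsion. Hence $H\mapsto s(M_H)$ is an equivariant map from the traceless hermitian matrices to $J(\Qb)\otimes\R$. Its source is the irreducible representation of dimension $8$. The group acts on its target through $\End(J)\otimes\R$, so only the representations of dimension $3$ occur in the complexified target. Thus all $s_k$ vanish. Lemma \ref{average} and Proposition \ref{formula} give
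$$M^2=\tfrac34\EE,\qquad t(C)=\tfrac23M^2+\EE=\tfrac32\EE .$$

It remains to identify these numbers. At an infinite place, $\mu_v=c_1(M)_v/3$ is the Arakelov form. Let $f_m$ be a real orthonormal basis of $L^2(\mu_v)$ with $-dd^cf_m=\lambda_mf_m\mu_v$. By \cite[\S2.5]{Z2},
$$\varphi(C)=\sum_{\lambda_m>0}\frac2{\lambda_m}\sum_{r,s}
\Bigl|\int f_m\,\tfrac i2\,dz_r\wedge d\bar z_s\Bigr|^2=2\EE .$$
Take $N=0$ and $\bar e=M/3$ in the proof of Proposition \ref{formula}. At infinite places $\bar\Delta$ has the curvature of the Arakelov metric, and at finite places it has the model metric up to a constant. The admissible metric is therefore obtained by subtracting $\int g_v\,\mu_v\otimes\mu_v$ from each $g_v$. Restrict to the diagonal and use \eqref{constant}. We find that $\omega_a$ is $2M-2\bar e=4\bar e$ plus a constant bundle of arithmetic degree $\bar e^2$. Consequently
$$\omega_a^2=16\bar e^2+8\bar e^2=\tfrac83M^2=2\EE=\varphi(C).$$
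Finally, Zhang's formula \cite[Theorem 1.3.1]{Z2} states that, if $(2g-2)e$ is canonical,
$$\langle\Delta_e,\Delta_e\rangle=\frac{2g+1}{2g-2}\,\omega_a^2-\sum_vw_v\varphi(X_v),$$
where the places of good reduction contribute zero. For $C$ this is $\frac34\varphi(C)=t(C)$.
\end{proof}

\begin{rem}
The map sending $X$ to the three invariants $j(E_r)$ is dominant and generically finite on the family of quartics with an action of $(\Z/2)^2$ \cite[\S4]{HLP}. The $j$-invariants in an isogeny class are dense in $\C$. So the curves of case (a) with Jacobian isogenous to $J(C)$ are dense in this family.
\end{rem}

\subsection{Two series of curves beginning with the Klein quartic}

\begin{cor}\label{modular}
Let $p\geq7$ be a prime with $p\equiv3\bmod4$, and let $h$ be the class number of $K=\Q(\sqrt{-p})$. Theorem \ref{main2} applies to $X(p)$, with $B$ an elliptic curve with CM by $K$ and $n=h(p-1)/2$. In particular, $X(p)-X(p)^-$ has infinite order modulo algebraic equivalence.
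\end{cor}
\begin{proof}
The substitution $\tau\mapsto p\tau$ identifies $S_2(\Gamma(p))$ with $S_2(\Gamma_0(p^2)\cap\Gamma_1(p))$. By Shimura (\cite{S1}, \cite[\S1]{S2}), the abelian variety of a newform has a factor $B$ exactly when the form is $\sum\psi(\mathfrak a)q^{N\mathfrak a}$ for a Hecke character $\psi$ of $K$ of type $(1,0)$. The level of this form is $pN\mathfrak f$, where $\mathfrak f$ is the conductor of $\psi$. The unit $-1$ excludes $\mathfrak f=1$. So $\mathfrak f=(\sqrt{-p})$, and there are $h(p-1)/2$ such characters.

We may thus take for $V$ the span of the corresponding forms $\sum a_me^{2\pi im\tau/p}$. In these forms $a_m=0$ unless $m$ is a nonzero square modulo $p$. Let $u$ be the automorphism $\tau\mapsto\tau+1$. Its eigenvalues on $V$ are of the form $e^{2\pi im/p}$ with such $m$. Since $-1$ is not a square modulo $p$, the element $u$ has no invariants in $V$ or in $\wedge^2V$. The same holds for every subgroup of order $p$ in $\mathrm{PSL}_2(\mathbb F_p)$, because these subgroups are conjugate.

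The curve $X(p)$ has good reduction away from $p$. Its semistable reduction at $p$ is described in \cite{BW,EP}. The components of positive genus are of two kinds. Each Igusa component is fixed pointwise by a subgroup of order $p$. The others, at most one for each supersingular $j$-invariant, are stable under the whole group. Lemma \ref{criteria}(3) and (4) give $(*)$.
\end{proof}

The second series consists of the curves $y^p=x(1-x)^m$, where $p\geq7$ is prime and $m^2+m+1\equiv0\bmod p$. They were studied by harmonic volume in \cite{T2}. Their Jacobians are isogenous to cubes of CM abelian varieties \cite{KR}, and the curves have potentially good reduction everywhere \cite{CM}. So Theorem \ref{main2} gives $t(X)>0$ for all of them.

\begin{rem}
Condition $(*)$ cannot be dropped from Theorem \ref{main2}, even for plane quartics. The Jacobian of $y^3=x^4+1$ has a repeated factor with CM by $\Q(i)$, and its cycle $X-X^-$ is torsion \cite{LS}. We have not decided whether $t(X)>0$ for all plane quartics with Jacobian isogenous to $J(C)$, with no assumption on automorphisms. Nor do we prove the relation between $\varphi(C)$ and the central derivative of a Hecke $L$-function which Theorem \ref{main1} and the Beilinson--Bloch conjecture together predict.
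\end{rem}

\end{document}
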